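\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Hit}{\mathrm{Hit}_n}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\A}{\mathcal A}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\Alt}{\mathfrak A}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title{The length spectrum of a generic Hitchin representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

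\begin{document}

\begin{abstract}
For a closed surface of genus at least $3$ and for every $n\geq3$, we show that a generic Hitchin representation in $\PSL_n(\R)$ is determined by its unmarked length spectrum, up to duality and automorphisms of the fundamental group. This extends a theorem of Wolpert for hyperbolic surfaces. For $n\geq 8$ and in every genus, we also prove that the length functions of closed curves on the Hitchin component satisfy no linear relations besides those obtained by iterating or reversing a curve. In particular the generic length spectrum is simple, which never happens for a hyperbolic surface. The same method shows that traces in $\SL_{12}(\C)$ separate the conjugacy classes of free groups and surface groups, answering a question of Lawton, Louder and McReynolds.
\end{abstract}

\maketitle

Let $S$ be a closed connected oriented surface of genus $g\geq2$, with fundamental group $\pi$. The Hitchin component $\Hit(S)$ consists of the deformations of the Fuchsian representations $\pi\to\PSL_2(\R)\to\PSL_n(\R)$, up to conjugation. Hitchin \cite{Hit} proved that it is a cell of dimension $d=2(g-1)(n^2-1)$. Building on the work of Labourie \cite{Lab} and Fock--Goncharov \cite{FG}, Bonahon and Dreyer \cite{BD} identified it with an open convex polytope by means of triangle and shear invariants.

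A \emph{closed curve} will be a non-trivial conjugacy class of $\pi$; it is \emph{indivisible} if it is not a proper power. For a Hitchin representation $\rho$ and a closed curve $c$, the matrix $\rho(c)$ has a lift to $\SL_n(\R)$ with eigenvalues $m_1^\rho(c)>\dots>m_n^\rho(c)>0$. Following \cite{BD}, these define $n-1$ lengths $\ell_a^\rho(c)$, and we also consider their usual average $L^\rho(c)$:
$$
\ell_a^\rho(c)=\log\frac{m_a^\rho(c)}{m_{a+1}^\rho(c)},\qquad L^\rho(c)=\log m_1^\rho(c)=\sum_{a=1}^{n-1}\frac{n-a}n\,\ell_a^\rho(c).
$$
The \emph{length spectrum} of $\rho$ is the list of the numbers $L^\rho(c)$, with multiplicities but with no record of the curves $c$. This article addresses two questions. Does the length spectrum determine the representation? Do the length functions determine the curve?

When $n=2$, both answers are classical. Vign\'eras \cite{Vig} and Sunada \cite{Sun} constructed non-isometric hyperbolic surfaces with the same length spectrum, but Wolpert \cite{Wol} proved that such surfaces are exceptional.

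\begin{thm}[Wolpert]
\label{thm:Wolpert}
Outside a proper real analytic subset of the Teichm\"uller space of $S$, a hyperbolic metric is determined up to isometry by its length spectrum.
\end{thm}

The second question has a negative answer for $n=2$. Horowitz \cite{Hor} found arbitrarily large families of non-conjugate elements of a free group that have the same trace in every representation in $\SL_2(\C)$. Randol \cite{Ran} deduced that the length spectrum of every hyperbolic surface has unbounded multiplicities. See \cite{And} for a survey.

In higher rank, the rigidity results that we know of concern the \emph{marked} length spectrum. Bridgeman, Canary, Labourie and Sambarino \cite{BCLS} showed that the function $c\mapsto L^\rho(c)$ determines $\rho$, and simple curves suffice when $g\geq3$ by \cite{BCL}. Variations on Theorem~\ref{thm:Wolpert} involving the character varieties of $\SL_2(\C)$ and $\PSL_2(\C)$ appear in \cite{BLS}. Our first result extends Wolpert's theorem to all ranks.

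We say that $\rho$ is \emph{generic} if the field generated by its traces has the largest possible transcendence degree, namely $d$. This excludes countably many proper analytic subsets of $\Hit(S)$. For a concrete example, take any point of the polytope of \cite{BD} whose coordinates are algebraic numbers spanning a $\Q$--vector space of dimension $d$; see \S\ref{subsect:Generic}. Let $\rho^*$ denote the dual representation, defined by $\rho^*(\gamma)={}^t\rho(\gamma)^{-1}$.

\begin{thm}
\label{thm:Rigidity}
Let $g\geq3$ and $n\geq3$. Suppose that $\rho$, $\rho'\in\Hit(S)$ have the same length spectrum, and that $\rho$ is generic. Then there is an automorphism $\psi$ of $\pi$ such that $\rho'$ is conjugate in $\PGL_n(\R)$ to $\rho\circ\psi$ or to $\rho^*\circ\psi$.
\end{thm}

For the second question, higher rank turns out to be very different from hyperbolic geometry. The obvious relations between lengths are $\ell_a(c^k)=k\,\ell_a(c)$ for $k\geq1$, and $\ell_a(c^{-1})=\ell_{n-a}(c)$. In large enough rank there are no others.

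\begin{thm}
\label{thm:Independence}
Let $g\geq2$ and $n\geq8$. Let $c_1$, \dots, $c_s$ be indivisible closed curves with $c_i\neq c_j^{\pm1}$ for $i\neq j$. Then the $s(n-1)$ functions $\rho\mapsto\ell_a^\rho(c_j)$ on $\Hit(S)$ are linearly independent over $\R$. If $\rho$ is generic, the numbers $\ell_a^\rho(c_j)$ are linearly independent over $\Q$; in particular, every multiplicity in the length spectrum of $\rho$ is equal to $1$.
\end{thm}

Lawton, Louder and McReynolds \cite{LLM} asked whether the examples of Horowitz have analogues in every dimension, or whether traces in one fixed dimension separate the conjugacy classes of a free group. They showed that the second alternative would make the conjugacy separability growth of free groups polynomial. We prove that this alternative holds.

\begin{thm}
\label{thm:Traces}
Let $\Gamma$ be a finitely generated non-abelian free group or the group $\pi$, and let $n\geq12$. If $\tr\rho(\gamma)=\tr\rho(\gamma')$ for every homomorphism $\rho\colon\Gamma\to\SL_n(\C)$, then $\gamma$ and $\gamma'$ are conjugate in $\Gamma$.
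\end{thm}

These statements have limitations. We do not know whether Theorem~\ref{thm:Independence} holds for $3\leq n\leq7$, nor whether Theorem~\ref{thm:Traces} holds for $3\leq n\leq 11$. Theorem~\ref{thm:Rigidity} leaves out genus $2$, and its exceptional set is a countable union of analytic subsets rather than a single one.

All three proofs study how the eigenvalues of $\rho(\gamma)$ are permuted when $\rho$ moves along a loop of complex representations. In \S\ref{sect:Words} we show that a word in $4\times4$ matrices can be read from the ramification of its eigenvalues. This step borrows from the recovery of a periodic pattern from its triple correlations \cite{GM}, and from the opening of spectral gaps for periodic Jacobi matrices \cite{Hoc}. In \S\ref{sect:Monodromy} we deduce that distinct curves have independent monodromies, which gives Theorem~\ref{thm:Independence} in \S\ref{sect:Relations}. Theorem~\ref{thm:Rigidity} is proved in \S\ref{sect:Rigidity}, and only needs the monodromy of one curve at a time. The idea of extracting a trace field from a length spectrum through the Galois groups of characteristic polynomials comes from Prasad and Rapinchuk \cite{PR}. Theorem~\ref{thm:Traces} is proved in \S\ref{sect:Traces}.

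\section{Words in generic matrices}
\label{sect:Words}

\subsection{The eigenvalue covering of a positive word}
\label{subsect:Covering}

Let $\A$ be a finite alphabet. A \emph{positive word} is a non-empty sequence $u=a_1a_2\dots a_N$ of letters of $\A$. It is \emph{indivisible} if it is not a proper power of another positive word. For a family of matrices $A=(A_a)\in\GL_m(\C)^\A$, we write $A(u)=A_{a_1}A_{a_2}\dots A_{a_N}$.

Over the Zariski open set where they are distinct, the eigenvalues of $A(u)$ form an $m$--sheeted covering $E_m(u)$. Taking all the $A_a$ equal shows that this open set is non-empty and that the covering is connected.

We say that two such coverings are \emph{equivalent} if they are isomorphic over a non-empty Zariski open set. They are then isomorphic over the whole set where both are defined, because the inclusion of a non-empty Zariski open subset in a smooth connected variety is surjective on fundamental groups. For instance, $E_m(u^k)$ is equivalent to $E_m(u)$. This section is devoted to the following statement.

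\begin{prop}
\label{prop:Positive}
Let $u$ and $u'$ be indivisible positive words. If $E_4(u)$ and $E_4(u')$ are equivalent, then $u'$ is a cyclic permutation of $u$.
\end{prop}

\subsection{Perturbing a multiple eigenvalue}

Suppose that $P\in\GL_m(\C)^\A$ is such that $P(u)$ is diagonalizable. Let $\theta$ be an eigenvalue of $P(u)$ of multiplicity $k$, with eigenspace $V_\theta$ and spectral projection $\Pi$. For a family $\xi=(\xi_a)$ of $m\times m$ matrices, set
\begin{equation}
\label{eq:Y}
Y_{u,\theta}(\xi)=\Pi\Bigl(\sum_{i=1}^N P_{a_1}\dots P_{a_{i-1}}\,\xi_{a_i}\,P_{a_{i+1}}\dots P_{a_N}\Bigr)\Pi\ \in\ \mathrm{End}(V_\theta).
\end{equation}
By first order perturbation theory \cite[Chap.~II]{Kat}, the $k$ eigenvalues of $(P+\epsilon\xi)(u)$ that are close to $\theta$ are of the form $\theta+\epsilon y+o(\epsilon)$, where $y$ ranges over the eigenvalues of $Y_{u,\theta}(\xi)$. This estimate is uniform for $\xi$ in a compact set.

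Let $\Disc Y$ be the discriminant of the characteristic polynomial of a $k\times k$ matrix $Y$. For $k\geq2$, it is an irreducible homogeneous polynomial of degree $k(k-1)$ in the entries of $Y$.

\begin{lem}
\label{lem:Discriminant}
Suppose that $E_4(u)$ and $E_4(u')$ are equivalent, and let $P\in\GL_4(\C)^\A$ be such that $P(u)$ and $P(u')$ are diagonalizable. Assume that:
\begin{enumerate}
\item $1$ is an eigenvalue of multiplicity $3$ of $P(u)$, and the linear map $Y_{u,1}$ is surjective;
\item each multiple eigenvalue $\theta$ of $P(u')$ has multiplicity at most $3$, and the polynomial $\Disc Y_{u',\theta}$ is not identically zero.
\end{enumerate}
Then $P(u')$ has an eigenvalue $\theta$ of multiplicity $3$, and $\Disc Y_{u',\theta}$ is a constant multiple of $\Disc Y_{u,1}$.
\end{lem}

\begin{proof}
By (1), the polynomial $\Delta=\Disc Y_{u,1}$ is irreducible of degree $6$. Let $\Delta'$ be the product of the polynomials $\Disc Y_{u',\theta}$ occurring in (2). These factors have degree $2$ or $6$, so it suffices to show that $\Delta$ divides $\Delta'$.

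If not, there is a smooth point of the hypersurface $\Delta=0$ at which $\Delta'\neq0$. Let $\xi(\tau)$ be a small loop around the hypersurface at this point. Along this loop, the eigenvalues of $Y_{u,1}$ undergo an odd permutation, while those of each $Y_{u',\theta}$ are not permuted. For $\epsilon$ small, the loop $P+\epsilon\xi(\tau)$ therefore has non-trivial monodromy in $E_4(u)$ and trivial monodromy in $E_4(u')$. This contradicts the equivalence of these coverings.
\end{proof}

\subsection{The Fourier coefficients of a word}

Let $u=a_1\dots a_N$ be indivisible, and let $\mu_N$ be the group of $N$--th roots of unity. For $\eta\in\mu_N$, define
$$
f(\eta)=\Bigl(\sum_{i\,:\,a_i=a}\eta^i\Bigr)_{a\in\A}\in\C^\A .
$$
Let $\Sigma$ be the set of those $\eta\in\mu_N$ with $f(\eta)\neq0$. It contains $1$, and is invariant under $\eta\mapsto\eta^{-1}=\overline\eta$. It also generates $\mu_N$. Indeed, if it were contained in $\mu_{N'}$ for a proper divisor $N'$ of $N$, Fourier inversion would show that the sequence $(a_i)$ has period $N'$.

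In general $\Sigma$ is smaller than $\mu_N$. To remedy this, we weight the letters by vectors. Suppose that $M\in\GL_2(\C)^\A$ is such that $1$ is a simple eigenvalue of $M(u)$. Choose a column vector $v$ and a row vector $\phi$ with $M(u)v=v$, $\phi M(u)=\phi$ and $\phi v=1$. Set
$$
v_i=M_{a_{i+1}}\dots M_{a_N}v,\qquad \phi_i=\phi M_{a_1}\dots M_{a_{i-1}},
$$
and
$$
y(\eta)=\Bigl(\sum_{i\,:\,a_i=a}\eta^iv_i\Bigr)_{a\in\A},\qquad y^*(\eta)=\Bigl(\sum_{i\,:\,a_i=a}\eta^{-i}\phi_i\Bigr)_{a\in\A}.
$$

\begin{lem}
\label{lem:Nonvanishing}
Given another positive word $u'$, one can choose $M$ so that $M(u')$ has distinct eigenvalues, and so that $y(\eta)\neq0$ and $y^*(\eta)\neq0$ for every $\eta\in\mu_N$.
\end{lem}

\begin{proof}
Let $Z\subset\GL_2(\C)^\A$ be the hypersurface defined by $\det(M(u)-\mathrm{Id})=0$. It is invariant under conjugation by $\GL_2(\C)$, and this connected group respects each irreducible component. It is also invariant under multiplication by $\mu_N$.

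For $\eta\in\mu_N$, let $C_\eta\subset Z$ be the curve formed by the families where all the $M_a$ are equal to $\diag(\eta,z)$, with $z\in\C^*$. When $z^N\neq1$, this is a smooth point of $Z$, as one sees by differentiating in the direction of the scalar multiples of $M$. Therefore $C_\eta$ is contained in a unique irreducible component $Z_\eta$ of $Z$, and $Z_\eta=\eta Z_1$.

We claim that all the $Z_\eta$ are equal. Let $\zeta\in\Sigma$, and consider the point $M^0$ where all the $M_a$ are equal to $\diag(\eta,\eta\zeta)$. There $M^0(u)=\mathrm{Id}$. By \eqref{eq:Y}, the four entries of the differential of $M\mapsto M(u)$ at $M^0$ are linear forms in four disjoint sets of variables. Up to non-zero factors, their coefficients are $f(1)$, $f(\zeta^{-1})$, $f(\zeta)$ and $f(1)$. This map is consequently a submersion at $M^0$. Near $M^0$, the hypersurface $Z$ is then the product of a smooth germ with the cone of singular $2\times2$ matrices, which is analytically irreducible. Hence only one component of $Z$ passes through $M^0$. But $M^0$ lies on $C_\eta$ and on a conjugate of $C_{\eta\zeta}$, so that $Z_\eta=Z_{\eta\zeta}$. The claim follows because $\Sigma$ generates $\mu_N$.

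Now consider the points $M\in Z_1$ such that $1$ is a simple eigenvalue of $M(u)$, such that $M(u')$ has distinct eigenvalues, and such that $y(1)$ and $y^*(1)$ are non-zero. They form a Zariski open set, which contains the general point of $C_1$. Since $Z_1$ is irreducible and $\mu_N$--invariant, there is an $M$ such that $\eta^{-1}M$ belongs to this open set for every $\eta\in\mu_N$. The vectors $y(1)$ and $y^*(1)$ associated with $\eta^{-1}M$ are non-zero multiples of the vectors $y(\eta)$ and $y^*(\eta)$ associated with $M$, and this concludes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:Positive}}

Write $u'=a_1'\dots a_{N'}'$, and let $M$ be given by Lemma~\ref{lem:Nonvanishing}. For $\eta_1$, $\eta_2\in\mu_N$ with $\eta_1/\eta_2\in\Sigma$, consider the block diagonal matrices
$$
P_a=M_a\oplus\eta_1\oplus\eta_2\in\GL_4(\C).
$$
Number the blocks $0$, $1$, $2$, and decompose each $\xi_a$ into blocks $\xi_a^{jk}$. The matrix $P(u)$ has $1$ as a triple eigenvalue, with one eigenvector in each block. In this basis, the entry $Y_{jk}$ of $Y_{u,1}(\xi)$ only involves $\xi^{jk}=(\xi_a^{jk})_{a\in\A}$. For the natural pairings, \eqref{eq:Y} gives
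\begin{equation}
\label{eq:Entries}
Y_{01}=\langle y^*(\eta_1),\xi^{01}\rangle,\quad
Y_{12}=\eta_1^{-1}\langle f(\eta_1/\eta_2),\xi^{12}\rangle,\quad
Y_{20}=\eta_2^{-1}\langle y(\eta_2),\xi^{20}\rangle .
\end{equation}
The same formulas with the indices $1$ and $2$ exchanged give $Y_{02}$, $Y_{21}$ and $Y_{10}$. These six linear forms are non-zero.

For the diagonal entries, use the \emph{scaling directions} $\xi_a=s_0M_a\oplus s_1\eta_1\oplus s_2\eta_2$, for which $Y_{u,1}(\xi)=N\diag(s_0,s_1,s_2)$. This proves that $Y_{u,1}$ is surjective. Each eigenvalue of $P(u')$ occurs at most once in each block, and the scaling directions also show that the polynomials $\Disc Y_{u',\theta}$ are non-zero. We can therefore apply Lemma~\ref{lem:Discriminant}.

First take $\eta_2=1$ and $\eta_1=\zeta\in\Sigma$. Since $P(u')$ has a triple eigenvalue, we find that $\zeta^{N'}=1$ and that $1$ is an eigenvalue of $M(u')$. As $\Sigma$ generates $\mu_N$, it follows that $N$ divides $N'$. Exchanging the two words, we conclude that $N=N'$. We can now define $f'$, $v_i'$, $y'$ and $y'^*$ for the word $u'$, using the same $M$.

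Return to arbitrary $\eta_1$, $\eta_2$ with $\eta_1/\eta_2\in\Sigma$. The triple eigenvalue of $P(u')$ is $1$. The matrices $Y=Y_{u,1}$ and $Y'=Y_{u',1}$ have proportional discriminants, and they coincide on the scaling directions. Therefore $\Disc Y=\Disc Y'$.

Add to a scaling direction arbitrary blocks $\xi^{01}$, $\xi^{12}$ and $\xi^{20}$. The characteristic polynomial of $Y$ is then $\prod_j(x-Ns_j)-q$, with $q=Y_{01}Y_{12}Y_{20}$. Its discriminant is a polynomial in $q$ whose linear coefficient is non-zero for general $(s_0,s_1,s_2)$. Comparing in $\Disc Y=\Disc Y'$ the terms that are linear in $\xi^{01}$, we obtain $Y_{01}Y_{12}Y_{20}=Y_{01}'Y_{12}'Y_{20}'$. By \eqref{eq:Entries}, this means that
$$
y'^*(\eta_1)\otimes f'(\eta_1/\eta_2)\otimes y'(\eta_2)=y^*(\eta_1)\otimes f(\eta_1/\eta_2)\otimes y(\eta_2)\neq0 .
$$

There are consequently non-zero numbers $c(\eta)$, $c^*(\eta)$ and $e(\zeta)$, for $\eta\in\mu_N$ and $\zeta\in\Sigma$, such that
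$$
y'(\eta)=c(\eta)y(\eta),\quad y'^*(\eta)=c^*(\eta)y^*(\eta),\quad f'(\zeta)=e(\zeta)f(\zeta),\quad c^*(\zeta\eta)e(\zeta)c(\eta)=1 .
$$
The coordinates of $f(1)$ and those of $f'(1)$ both add up to $N$, so that $e(1)=1$ and $c^*=1/c$. Thus $c(\zeta\eta)=e(\zeta)c(\eta)$ for every $\zeta\in\Sigma$ and $\eta\in\mu_N$. Because $\Sigma$ generates $\mu_N$, the function $c/c(1)$ is a character of $\mu_N$. In other words, there is an integer $h$ such that
$$
y'(\eta)=c(1)\,\eta^h\,y(\eta)\quad\text{for every }\eta\in\mu_N.
$$
Apply Fourier inversion to the $a$--th coordinate of this identity, counting indices modulo $N$. Since the vectors $v_i$ and $v_i'$ are non-zero, we find that $a_{i+h}'=a$ if and only if $a_i=a$. This holds for each letter $a$, and $u'$ is therefore a cyclic permutation of $u$. \qed

\section{The monodromy of eigenvalues}
\label{sect:Monodromy}

Let $\Gamma$ be either a free group $F$ of finite rank $r\geq2$, or the group $\pi$. The variety $\Hom(\Gamma,\SL_n(\C))$ is irreducible, and smooth at irreducible representations; see \cite{RBC,Gol} for the case of $\pi$. Given non-trivial $\gamma_1$, \dots, $\gamma_s\in\Gamma$, consider the smooth points $\rho$ at which each $\rho(\gamma_j)$ has distinct eigenvalues. We will see that this set is non-empty. Its fundamental group permutes the eigenvalues, and this defines a \emph{monodromy group} contained in the product $\Sym_n^s$ of $s$ symmetric groups. It is also the Galois group of the characteristic polynomials of the $\rho(\gamma_j)$ over the function field of $\Hom(\Gamma,\SL_n(\C))$. Let $\Alt_n\subset\Sym_n$ be the alternating group.

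\begin{thm}
\label{thm:Monodromy}
{\upshape(1)} For $n\geq3$ and $\gamma\in\Gamma-\{1\}$, the map $\rho\mapsto\rho(\gamma)$ has dense image in $\SL_n(\C)$, and the monodromy group of $\gamma$ contains $\Alt_n$.

{\upshape(2)} Let $n\geq8$, and let $\gamma_1$, \dots, $\gamma_s\in\Gamma$ be indivisible, with $\gamma_i$ not conjugate to $\gamma_j^{\pm1}$ for $i\neq j$. Then their monodromy group contains $\Alt_n^s$.
\end{thm}

We begin with the free group $F$. In this case the density statement is a theorem of Borel \cite{Bor}, valid for all $n\geq2$. It is convenient to use $\Hom(F,\GL_n(\C))=\GL_n(\C)^r$ instead of $\SL_n(\C)^r$. The multiplication map $(\C^*)^r\times\SL_n(\C)^r\to\GL_n(\C)^r$ is a finite covering with abelian deck group, and scalars do not permute eigenvalues. The monodromy group over $\SL_n(\C)^r$ therefore contains the commutator subgroup of the monodromy group over $\GL_n(\C)^r$. As $[\Sym_n,\Sym_n]=\Alt_n$, and as $\Alt_n$ is perfect for $n\geq5$, Theorem~\ref{thm:Monodromy} for $F$ follows from Lemmas~\ref{lem:One} and \ref{lem:Several} below.

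\subsection{One element of a free group}

\begin{lem}
\label{lem:One}
For $w\in F-\{1\}$, the monodromy group of $w$ over $\GL_n(\C)^r$ is $\Sym_n$.
\end{lem}

\begin{proof}
We argue by induction, the case $n=1$ being trivial. Restrict to the block diagonal representations in $\GL_{n-1}(\C)\times\GL_1(\C)$. For a general such representation the eigenvalues of $\rho(w)$ are distinct, by Borel's theorem when $n\geq3$. The induction hypothesis then shows that the monodromy group contains $\Sym_{n-1}$.

If it were not equal to $\Sym_n$, it would fix an eigenvalue. This eigenvalue would be a rational function on $\GL_n(\C)^r$ which, like its inverse, is integral over the ring of regular functions. It would thus be a nowhere vanishing regular function, and would be constant on $\SL_n(\C)^r$. This contradicts Borel's theorem.
\end{proof}

\subsection{Turning inverses into new letters}
\label{subsect:Doubling}

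Let $\A$ consist of the $r$ generators of $F$ and of their inverses. A cyclically reduced element $w\in F$ is then a positive word in $\A$, whose length we denote by $|w|$. Note that a family $A\in\GL_m(\C)^\A$ involves no relation between $A_a$ and $A_{a^{-1}}$. The following construction, reminiscent of the matrix-valued shear coordinates of \cite{GK}, realizes any such family as the leading term of a representation of dimension $2m$.

Choose $2r$ distinct lines $D_a\subset\C^2$, indexed by $a\in\A$, and let $p_a$ be the projection onto $D_a$ parallel to $D_{a^{-1}}$. For $t>0$, set
$$
\rho_{A,t}(a)=t\,A_a\otimes p_a+t^{-1}A_{a^{-1}}^{-1}\otimes p_{a^{-1}}\in\GL_{2m}(\C).
$$
Since $p_a$ and $p_{a^{-1}}$ are complementary projections, $\rho_{A,t}(a^{-1})=\rho_{A,t}(a)^{-1}$. This defines a representation of $F$.

The product $p_ap_b$ vanishes only when $b=a^{-1}$. For a non-trivial cyclically reduced word $w$, the matrix $p(w)$ therefore has rank $1$ and a non-zero trace $\tau_w$. In addition,
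\begin{equation}
\label{eq:Limit}
\lim_{t\to\infty}t^{-|w|}\rho_{A,t}(w)=A(w)\otimes p(w),
\end{equation}
uniformly for $A$ in a compact set. For $t$ large, $\rho_{A,t}(w)$ consequently has $m$ large eigenvalues, asymptotic to those of $t^{|w|}\tau_wA(w)$. Applying this to $w^{-1}$, it also has $m$ small eigenvalues, whose inverses are asymptotic to those of $t^{|w|}\tau_{w^{-1}}A(w^{-1})$.

\subsection{Several elements of a free group}

\begin{lem}
\label{lem:Several}
Let $n\geq8$, and let $w_1$, \dots, $w_s\in F$ be indivisible, with $w_i$ not conjugate to $w_j^{\pm1}$ for $i\neq j$. Then their monodromy group over $\GL_n(\C)^r$ contains $\Alt_n^s$.
\end{lem}

\begin{proof}
First consider two elements $w$ and $w'$, which we can assume to be cyclically reduced. By Lemma~\ref{lem:One}, their monodromy group surjects onto both factors of $\Sym_n\times\Sym_n$. By Goursat's lemma, it either contains $\Alt_n\times\Alt_n$ or is the graph of an automorphism of $\Sym_n$. In the second case the automorphism is inner because $n\neq6$, so that the eigenvalues of $\rho(w)$ and those of $\rho(w')$ form isomorphic coverings. Let us rule this out.

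Let $V\subset\GL_4(\C)^\A$ be the open set where the four coverings $E_4(w^{\pm1})$ and $E_4(w'^{\pm1})$ are defined. If $n>8$, fix a representation $\rho_0$ of dimension $n-8$ for which $\rho_0(w)$ and $\rho_0(w')$ each have distinct eigenvalues. Take finitely many loops generating $\pi_1(V)$, and their images under $A\mapsto\rho_{A,t}\oplus\rho_0$ for a large $t$. By \S\ref{subsect:Doubling}, these loops act on the eigenvalues for $w$ as they do on the disjoint union of $E_4(w)$, of $E_4(w^{-1})$ and of $n-8$ trivial sheets. The same holds for $w'$. The two disjoint unions are therefore isomorphic coverings of $V$.

Since each $E_4$ is connected, $E_4(w)$ is equivalent to $E_4(w')$ or to $E_4(w'^{-1})$. By Proposition~\ref{prop:Positive}, $w$ is a cyclic permutation of $w'$ or of $w'^{-1}$, contrary to our hypothesis. This proves the case $s=2$.

In general, fix $j$. For $i\neq j$, let $G_i$ be the normal subgroup of the monodromy group that acts trivially on the eigenvalues for $w_i$. Its projection to the $j$--th factor contains $\Alt_n$. The iterated commutator of the $G_i$ acts trivially on all factors but the $j$--th, and its projection to that factor still contains the perfect group $\Alt_n$.
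\end{proof}

\subsection{Surface groups}
\label{subsect:Surface}

By the work of Sela \cite{Sel} and Kharlampovich--Myasnikov \cite{KM}, the group $\pi$ satisfies the same first order sentences as a non-abelian free group. We use this as follows.

\begin{lem}
\label{lem:FreeQuotient}
Given finitely many elements of $\pi$, there is a surjective homomorphism from $\pi$ to a non-abelian free group which preserves each of the following properties of these elements: being non-trivial; not being conjugate to another given element; commuting with no conjugate of another given element.
\end{lem}

\begin{proof}
Express the elements as words in standard generators $x_1$, \dots, $x_{2g}$ of $\pi$. Consider the sentence asserting the existence of $x_1$, \dots, $x_{2g}$ that satisfy the surface relation, such that $[x_1,x_2]\neq1$, and for which the words have the required properties. This is a first order sentence, and it is true in $\pi$. It is therefore true in a free group. The subgroup generated by a solution is the quotient we need.
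\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Monodromy} for $\Gamma=\pi$]
Let $\pi\to F$ be given by Lemma~\ref{lem:FreeQuotient}. The irreducible representations of $F$ give smooth points of $\Hom(\pi,\SL_n(\C))$. Hence the monodromy group of a family of elements of $\pi$ contains that of their images in $F$. Part (1) immediately follows.

In Part (2), $\gamma_i$ commutes with no conjugate of $\gamma_j$ when $i\neq j$, because centralizers of non-trivial elements of $\pi$ are cyclic. The images of the $\gamma_j$ are therefore powers of indivisible elements $w_j\in F$ that satisfy the hypothesis of Lemma~\ref{lem:Several}. Passing to powers does not change the monodromy group.
\end{proof}

\section{Relations between length functions}
\label{sect:Relations}

\subsection{Generic Hitchin representations}
\label{subsect:Generic}

Let $X$ be the quotient of $\Hom(\pi,\SL_n(\C))$ by conjugation. It is an irreducible affine variety of dimension $d$ defined over $\Q$, and its coordinate ring $\Q[X]$ is generated by the trace functions \cite{Pro}.

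Hitchin representations lift to $\SL_n(\R)$, and are absolutely irreducible \cite{Hit,Lab}. Choosing the lift continuously identifies $\Hit(S)$ with a subset $H$ of the real locus $X(\R)$. The set $H$ is open in $X(\R)$ and consists of smooth points, so that it is Zariski dense in $X$. It is also closed, because the map from the space of closed $\SL_n(\R)$--orbits of real representations to $X(\R)$ is proper \cite{RS}. Thus $H$ is a connected component of $X(\R)$.

From now on we identify $\Hit(S)$ with $H$. The eigenvalues of $\rho(\gamma)$ are the numbers $\pm m_a^\rho(\gamma)$, for a sign that is independent of $a$ and of $\rho\in H$, and that is the same for $\gamma$ and $\gamma^{-1}$. We write $m_a(\gamma)$, $\ell_a(\gamma)$ and $L(\gamma)$ for the corresponding real analytic functions on $H$.

Let $\Q[\rho]\subset\R$ be the ring generated by the traces of $\rho$, and let $\Q(\rho)$ be its fraction field. By definition, $\rho$ is generic when $\Q(\rho)$ has transcendence degree $d$. This is equivalent to the property that evaluation at $\rho$ is an isomorphism $\Q[X]\to\Q[\rho]$.

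The triangle and shear invariants of \cite{BD} are logarithms of rational projective invariants of eigenflags of matrices $\rho(\gamma)$. Their exponentials are therefore algebraic over $\Q(\rho)$. If the invariants are algebraic numbers spanning a $\Q$--vector space of dimension $d$, the Lindemann--Weierstrass theorem then shows that $\rho$ is generic, as announced in the introduction.

Let $\mathcal N$ be the ring of real analytic functions on $H$ that are algebraic over $\Q(X)$. It contains the functions $m_a(\gamma)^{\pm1}$.

\begin{lem}
\label{lem:Evaluation}
If $\rho$ is generic, evaluation at $\rho$ is injective on $\mathcal N$.
\end{lem}

\begin{proof}
Since $H$ is connected, $\mathcal N$ has no zero divisors. A non-zero $f\in\mathcal N$ consequently satisfies an equation $\sum_jq_jf^j=0$ with $q_j\in\Q[X]$ and $q_0\neq0$. As $q_0(\rho)\neq0$, we have $f(\rho)\neq0$.
\end{proof}

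\subsection{Proof of Theorem~\ref{thm:Independence}}

A linear relation between the functions $\ell_a(c_j)$ can be rewritten as
$$
\sum_{j=1}^s\sum_{a=1}^nk_{j,a}\log m_a(c_j)=0,\qquad\text{with }\sum_{a=1}^nk_{j,a}=0\text{ for every }j .
$$
We have to show that the $k_{j,a}$ vanish.

The lifts of Hitchin representations form an open subset of the smooth real points of $\Hom(\pi,\SL_n(\C))$. Near such a point, label the eigenvalues of $\rho(c_j)$ as holomorphic functions $\lambda_{j,a}$, equal to $\pm m_a(c_j)$ on the real points. The holomorphic form $\sum k_{j,a}\,d\log\lambda_{j,a}$ vanishes on the real points. It therefore vanishes identically, and so do all its analytic continuations.

Fix $j$ and $\sigma\in\Alt_n$. By Theorem~\ref{thm:Monodromy}(2), one of these continuations permutes the $\lambda_{j,a}$ by $\sigma$ and leaves all other eigenvalues fixed. Subtracting the two relations gives
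$$
\sum_{a=1}^n(k_{j,a}-k_{j,\sigma^{-1}(a)})\,d\log\lambda_{j,a}=0 .
$$
By the density statement of Theorem~\ref{thm:Monodromy}(1), the only relation between the forms $d\log\lambda_{j,1}$, \dots, $d\log\lambda_{j,n}$ is that their sum is $0$. The coefficients $k_{j,a}-k_{j,\sigma^{-1}(a)}$ are thus independent of $a$, and they vanish because their sum does. Since $\Alt_n$ is transitive, $k_{j,a}$ is independent of $a$, and is therefore $0$.

Now let $\rho$ be generic. An integral linear relation between the numbers $\ell_a^\rho(c_j)$ states that a monomial in the functions $m_a(c_j)^{\pm1}$ takes the value $1$ at $\rho$. By Lemma~\ref{lem:Evaluation} it holds on all of $H$, and is consequently trivial. Finally, for $k\geq1$ the number $L^\rho(c_j^{k})$ is equal to $\frac kn\sum_a(n-a)\ell_a^\rho(c_j)$, while $L^\rho(c_j^{-k})=\frac kn\sum_aa\,\ell_a^\rho(c_j)$. All these numbers are therefore distinct. \qed

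\section{Recovering a representation from its length spectrum}
\label{sect:Rigidity}

Throughout this section, $n\geq3$ and $\rho\in H$ is generic. Two elements $\gamma$, $\delta\in\pi$ that do not commute satisfy
\begin{equation}
\label{eq:Asymptotic}
\lim_{k\to+\infty}\frac{m_1(\gamma\delta^k)}{m_1(\delta)^k}\in\left]0,\infty\right[\quad\text{at every point of }H.
\end{equation}
Indeed, the limit is the absolute value of the trace of the product of the image of $\gamma$ with the projection onto the top eigenline of the image of $\delta$. It is non-zero because the flag curve sends distinct points of the circle at infinity to transverse flags \cite{Lab}.

\subsection{Reducible characteristic polynomials are rare}

Let $K\subset\C$ be a finite extension of $\Q(\rho)$. We say that $\gamma\in\pi-\{1\}$ is \emph{$K$--irreducible} for $\rho$ if the characteristic polynomial of $\rho(\gamma)$ is irreducible over $K$, and \emph{$K$--reducible} otherwise.

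\begin{lem}
\label{lem:Split}
Every $\gamma\neq1$ is $\Q(\rho)$--irreducible. If $K$ is Galois over $\Q(\rho)$ and if $\gamma$ is $K$--reducible, then all the eigenvalues of $\rho(\gamma)$ belong to $K$.
\end{lem}

\begin{proof}
By Theorem~\ref{thm:Monodromy}(1), the Galois group of the characteristic polynomial over $\Q(\rho)\cong\Q(X)$ is $\Alt_n$ or $\Sym_n$. The Galois group over $K$ is a normal subgroup of this primitive permutation group, and is therefore either transitive or trivial.
\end{proof}

\begin{lem}
\label{lem:Rare}
If $\gamma$ and $\delta$ do not commute, $\gamma\delta^k$ is $K$--irreducible for all large $k$.
\end{lem}

\begin{proof}
Enlarging $K$, we can assume that it is Galois over $\Q(\rho)$ and contains $m_1^\rho(\delta)$. Suppose that the set $I$ of those $k\geq0$ for which $\gamma\delta^k$ is $K$--reducible is infinite. Let $G$ be the multiplicative group of positive functions on $H$ generated by $m_1(\delta)$ and by the $m_1(\gamma\delta^k)$ with $k\in I$.

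By Lemmas~\ref{lem:Evaluation} and \ref{lem:Split}, evaluation at $\rho$ embeds $G$ in the group of units of the integral closure of $\Q[\rho]$ in $K$. This ring is a finitely generated $\Q$--algebra without zero divisors. Its group of units is therefore finitely generated modulo algebraic numbers \cite{Ros}. An element of $G$ whose value at $\rho$ is algebraic is constant, again by Lemma~\ref{lem:Evaluation}. Hence $G$ modulo constant functions is a free abelian group, with a finite basis $f_1$, \dots, $f_p$.

The functions $\log f_i$ are linearly independent over $\R$ modulo constants. To see this, view the $f_i$ as rational functions on a normal projective variety. Their divisors are independent over $\Z$, hence over $\R$, whereas taking residues in a relation $\sum t_i\,d\log f_i=0$ gives $\sum t_i\operatorname{div}f_i=0$. So, modulo constants, $\log G$ is a lattice in a finite-dimensional vector space of functions on $H$.

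For $k\in I$, the function $h_k=\log m_1(\gamma\delta^k)-k\log m_1(\delta)$ belongs to $\log G$. By \eqref{eq:Asymptotic}, $h_k$ converges pointwise to a function $h_\infty$. By discreteness of the lattice, $h_k-h_\infty$ is a constant function for all large $k\in I$.

We now evaluate this constant at a Fuchsian representation, where $\delta$ acts by $\pm\diag(\mathrm e^{\ell/2},\mathrm e^{-\ell/2})$ and $\gamma$ by $\left(\begin{smallmatrix}x&y\\z&w\end{smallmatrix}\right)\in\SL_2(\R)$. The four entries are non-zero because $\gamma$ and $\delta$ do not commute. From the value $x\mathrm e^{k\ell/2}+w\mathrm e^{-k\ell/2}$ of the trace of $\gamma\delta^k$, up to sign, we obtain
$$
h_k-h_\infty\sim(n-1)\frac{yz}{x^2}\,\mathrm e^{-k\ell}\qquad\text{as }k\to+\infty .
$$
Two Fuchsian representations that give different lengths $\ell$ to $\delta$ thus provide incompatible estimates, which is the desired contradiction.
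\end{proof}

\begin{lem}
\label{lem:Generate}
The $\Q$--algebra $\Q[\rho]$ is generated by the coefficients of the characteristic polynomials of the $\rho(\gamma)$ with $\gamma$ $K$--irreducible.
\end{lem}

\begin{proof}
Let $\gamma\neq1$. If $\alpha$ and $\beta\in\pi$ do not commute, at most one of the elements $\alpha\beta^j$ commutes with $\gamma$. By Lemma~\ref{lem:Rare}, we can therefore find a $K$--irreducible $\delta$ that does not commute with $\gamma$, and then an integer $k$ such that $\gamma\delta^k$, \dots, $\gamma\delta^{k+n-1}$ are $K$--irreducible. Since $\det\rho(\delta)=1$, the Cayley--Hamilton theorem gives $\rho(\delta)^{-k}=\sum_{j=0}^{n-1}q_j\,\rho(\delta)^j$, where the $q_j$ are polynomials in the coefficients of the characteristic polynomial of $\rho(\delta)$. Then $\tr\rho(\gamma)=\sum_jq_j\tr\rho(\gamma\delta^{k+j})$.
\end{proof}

\subsection{An automorphism of the character variety}

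Suppose that $\rho'\in H$ has the same length spectrum as $\rho$. There is then a permutation $\beta$ of the set of closed curves such that $m_1^{\rho'}(\beta c)=m_1^\rho(c)$ for every $c$.

\begin{lem}
\label{lem:AlsoGeneric}
The representation $\rho'$ is generic, and the fields $\Q(\rho)$ and $\Q(\rho')$ have the same algebraic closure in $\C$.
\end{lem}

\begin{proof}
Let $\Omega$ be the algebraic closure of $\Q(\rho)$, and let $\Omega_0\subset\Omega$ be the algebraic closure of the field generated by the numbers $m_1^\rho(c)$. These numbers are algebraic over $\Q(\rho')$, whose transcendence degree is at most $d$. It therefore suffices to show that $\Omega_0=\Omega$.

If not, there is a non-zero derivation $D$ of $\Omega$ that vanishes on $\Omega_0$. The finitely generated field $\Q(\rho)$ is sent by $D$ into a finite extension $K$. By uniqueness of the extension of derivations to algebraic extensions, $D$ preserves $K$ and commutes with the Galois group of $\Omega$ over $K$. If $\gamma$ is $K$--irreducible, $D$ consequently kills not only $m_1^\rho(\gamma)$, but all the eigenvalues of $\rho(\gamma)$. By Lemma~\ref{lem:Generate}, $D$ vanishes on $\Q(\rho)$, and therefore on $\Omega$. This is a contradiction.
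\end{proof}

\begin{prop}
\label{prop:Automorphism}
There is an automorphism $\Phi$ of $X$, defined over $\Q$, such that $\Phi(H)=H$, such that $\Phi(\rho)=\rho'$, and such that $L(\beta c)\circ\Phi=L(c)$ on $H$ for every closed curve $c$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:AlsoGeneric}, there is a finite Galois extension $K$ of $\Q(\rho')$ that is also a finite extension of $\Q(\rho)$. Let $c$ be $K$--irreducible for $\rho$. Then $m_1^{\rho'}(\beta c)=m_1^\rho(c)$ does not belong to $K$. Applying Lemma~\ref{lem:Split} to the generic representation $\rho'$, we see that $\beta c$ is $K$--irreducible for $\rho'$.

The characteristic polynomials of $\pm\rho(c)$ and $\pm\rho'(\beta c)$, for the appropriate signs, are then irreducible over $K$ and have a common root. They are therefore equal. Lemma~\ref{lem:Generate} now shows that $\Q[\rho]\subset\Q[\rho']$, and equality holds by symmetry.

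The two evaluation isomorphisms from $\Q[X]$ to $\Q[\rho]=\Q[\rho']$ differ by an automorphism of $\Q[X]$. This provides an automorphism $\Phi$ of $X$ with $\Phi(\rho)=\rho'$. It permutes the connected components of $X(\R)$, and so preserves $H$. Finally, the functions $m_1(\beta c)\circ\Phi$ and $m_1(c)$ belong to $\mathcal N$ and agree at $\rho$. By Lemma~\ref{lem:Evaluation}, they are equal.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:Rigidity}}

In addition to Theorem~\ref{thm:Wolpert}, we need two known rigidity properties.

\medskip
\noindent\textsc{Entropy Rigidity} (Potrie--Sambarino \cite{PS}). For $\rho_1\in\Hit(S)$, the exponential growth rate in $T$ of the number of closed curves with $L^{\rho_1}(c)\leq T$ is at most $\frac2{n-1}$. Equality holds exactly when $\rho_1$ is Fuchsian.

\medskip
\noindent\textsc{Simple Length Rigidity} (Bridgeman--Canary--Labourie \cite{BCL}). Let $g\geq3$. Two Hitchin representations $\rho_1$, $\rho_2$ with $L^{\rho_1}(c)=L^{\rho_2}(c)$ for every oriented non-separating simple closed curve $c$ are conjugate in $\PGL_n(\R)$.
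\medskip

Let $\Phi$ be given by Proposition~\ref{prop:Automorphism}. It preserves the length spectrum of every point of $H$. By Entropy Rigidity, it therefore respects the Fuchsian locus $\mathcal T\subset H$. On this copy of the Teichm\"uller space, $L(c)$ is $\frac{n-1}2$ times the hyperbolic length of $c$.

Each automorphism $\psi$ of $\pi$ defines an automorphism $\psi^*$ of $X$ preserving $H$, by precomposition with $\psi$ followed, when $n$ is even, by multiplication by a suitable character $\pi\to\{\pm1\}$. By Theorem~\ref{thm:Wolpert}, the countably many closed sets $\{\rho_1\in\mathcal T;\ \Phi(\rho_1)=\psi^*(\rho_1)\}$ cover a dense open subset of $\mathcal T$. One of them has non-empty interior by Baire's theorem, and is equal to $\mathcal T$ by analyticity. Composing $\Phi$ with the inverse of this $\psi^*$, and modifying $\rho'$ and $\beta$ accordingly, we can assume that $\Phi$ is the identity on $\mathcal T$.

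The curves $c$ and $\beta c$ now have the same length for every hyperbolic metric. Let $c$ be simple, and consider a metric for which $c$ is very short while all other simple closed geodesics have length bounded away from $0$. The collar lemma shows that $\beta c$ is a power of $c$, and then that $\beta c=c^{\pm1}$. Thus $\beta$ permutes the pair $\{c,c^{-1}\}$, and there is a sign $\epsilon(c)$ such that
$$
L(c)\circ\Phi=L(c^{\epsilon(c)}).
$$
By Lemma~\ref{lem:Split}, the characteristic polynomial of $c$ is irreducible over $\Q(X)$, and is therefore determined by the function $L(c)$. This has two consequences. The first one is that $\Phi(\rho_1)(c)$ and $\rho_1(c^{\epsilon(c)})$ have the same characteristic polynomial, for every $\rho_1\in H$. For the second one, suppose that $c$ is non-separating. Diagonal representations show that the trace functions of $c$ and $c^{-1}$ are different, since $n\geq3$. Hence $L(c)\neq L(c^{-1})$, and the sign $\epsilon(c)$ is uniquely determined.

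We claim that $\epsilon(c)$ is the same for all non-separating simple closed curves. Any two of these are connected by a chain of simple closed curves in which consecutive ones cross exactly once \cite[\S4.1]{FM}. It therefore suffices to consider simple loops $\gamma$, $\delta\in\pi$ that cross once, at the base point. Each $\gamma\delta^k$ then represents a non-separating simple closed curve.

Choose a point of $H$ where $L(\delta)\neq L(\delta^{-1})$. At this point, divide the relation $L(\gamma\delta^k)\circ\Phi=L\bigl((\gamma\delta^k)^{\epsilon(\gamma\delta^k)}\bigr)$ by $k$, and use \eqref{eq:Asymptotic}. This shows that $\epsilon(\gamma\delta^k)=\epsilon(\delta)$ for all large $k$. For every $\rho_1\in H$, the two sequences
$$
k\longmapsto\tr\Phi(\rho_1)(\gamma\delta^k)\qquad\text{and}\qquad k\longmapsto\tr\rho_1\bigl((\gamma\delta^k)^{\epsilon(\delta)}\bigr)
$$
consequently agree for large $k$. They also satisfy the same linear recurrence, given by the common characteristic polynomial of $\Phi(\rho_1)(\delta)$ and $\rho_1(\delta^{\epsilon(\delta)})$. As this polynomial has a non-zero constant term, the sequences agree for $k=0$. This gives $\epsilon(\gamma)=\epsilon(\delta)$, and proves the claim.

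If the common sign is $+1$, then $\rho'=\Phi(\rho)$ and $\rho$ give the same length to all non-separating simple closed curves. If it is $-1$, the same holds for $\rho'$ and $\rho^*$. In both cases, Simple Length Rigidity completes the proof. \qed

\section{Elements with the same trace}
\label{sect:Traces}

\begin{proof}[Proof of Theorem~\ref{thm:Traces}]
By Lemma~\ref{lem:FreeQuotient}, it is enough to consider two cyclically reduced elements $w$, $w'$ of a free group $F$. By Borel's theorem, a non-trivial element has a non-constant trace function, so we can assume that $w$ and $w'$ are both non-trivial.

Restrict the identity $\tr\rho(w)=\tr\rho(w')$ to diagonal representations in $\SL_n(\C)$. Since $n\geq3$, the linear independence of characters shows that $w$ and $w'$ have the same image in the abelianization of $F$. The identity consequently extends to $\GL_n(\C)$ by rescaling. Adding trivial summands, it also holds for $\GL_{12}(\C)$.

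Apply it to the representations $\rho_{A,t}$ of \S\ref{subsect:Doubling}, with $m=6$. When all the $A_a$ are the identity, \eqref{eq:Limit} gives $|w|=|w'|$ and $\tau_w=\tau_{w'}$. For general $A$, it then gives $\tr A(w)=\tr A(w')$. This holds for $6\times6$ matrices, and therefore for matrices of any smaller size.

The exterior powers of $\C^4$ have dimension at most $6$. It follows that $A(w)$ and $A(w')$ have the same characteristic polynomial for every $A\in\GL_4(\C)^\A$. Write $w=u^k$ and $w'=u'^{k'}$ with $u$ and $u'$ indivisible. The coverings $E_4(u)$ and $E_4(u')$ are equivalent, and $u'$ is a cyclic permutation of $u$ by Proposition~\ref{prop:Positive}. Finally, $k=k'$ because $|w|=|w'|$.
\end{proof}

In particular, when $n\geq12$, the traces of a single generic Hitchin representation distinguish all the conjugacy classes of $\pi$. We conclude with the application to finite quotients that was anticipated in \cite{LLM}.

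\begin{cor}
For each $r\geq2$, there is a constant $C$ with the following property. If two elements of length at most $N$ in the free group of rank $r$ are not conjugate, they have non-conjugate images under some homomorphism to $\SL_{12}(\Z/p\Z)$, for a prime $p\leq CN$.
\end{cor}

\begin{proof}
Send each generator to a fixed product of elementary matrices with independent variable entries, long enough to represent every element of $\SL_{12}(\C)$. By Theorem~\ref{thm:Traces}, the difference between the traces of the two elements is a non-zero polynomial with integer coefficients. Its degree is at most $C_1N$ and its coefficients are bounded by $\mathrm e^{C_1N}$, for a constant $C_1$ depending only on $r$.

By Chebyshev's estimates, there is a constant $C$ such that the product of the primes $p$ with $C_1N<p\leq CN$ is larger than $\mathrm e^{C_1N}$. The polynomial is then non-zero modulo one of these primes. Since its degree is less than $p$, it takes a non-zero value at some point with coordinates in $\Z/p\Z$.
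\end{proof}

\end{document}
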